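\documentclass{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[algo2e,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bff}{\boldsymbol{f}}
\newcommand{\bphi}{\boldsymbol{\phi}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Id}{\mathrm{Id}}
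\newcommand{\Ball}{\mathsf{Ball}}
\newcommand{\sketch}{\texttt{Sketch}}

\title{Outlasting the Attacker with the Kernel Trick:\\ Fixed Sketches Beyond the Quadratic Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fixed linear sketch of size $k$ can answer about $k^2$ adaptive Euclidean norm queries, and recent attacks show that no estimator, however it uses its history, can do much better. We show that this barrier is not a consequence of compression alone. We construct a fixed nonlinear map to $k$ bits from which a responder estimates all pairwise distances among $k^{\Omega(\log B)}$ adaptively chosen vectors to within a factor $B$. In particular, for every $\gamma>0$, sketches of $Q^{\gamma}$ bits support $Q$ adaptive inputs with a constant approximation factor, and sketches of polylogarithmic size support them with a factor $Q^{o(1)}$. The guarantee is unconditional and holds even when the attacker sees every sketch. The map has no state and no fresh randomness. It applies a secret linear sketch, selected by hashing, to public random Fourier features. An attacker can damage this map only near places that it queries heavily, and we use those same queries as relays for the comparisons that it has damaged.
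\end{abstract}

\section{Introduction}\label{sec:intro}

The AMS sketch~\cite{AMS}, the Johnson--Lindenstrauss transform~\cite{JL} and \texttt{CountSketch}~\cite{CCF} replace a long vector by a short one. The map is drawn once and then kept fixed, so that vectors sketched at different times or on different machines can be compared later. When the inputs do not depend on the map, sketches of size $k$ approximate all distances among $2^{\Omega(k)}$ vectors.

The picture changes when inputs are {\em adaptive}, that is, chosen after seeing earlier outputs. Estimators based on differential privacy support $\tilde\Omega(k^2)$ adaptive queries~\cite{HKMMS,CLNSSS}, and a recent mechanism improves the dependence on the accuracy~\cite{GLLMWYZ}. A sequence of attacks shows that linear maps can go no further. Hardt and Woodruff~\cite{HW} broke every linear norm sketch with a fixed estimator using $\mathrm{poly}(k,B)$ queries, where $B$ is the approximation factor, and this was extended to integer sketches in~\cite{Lifting}. Cohen, Nelson, Sarl\'os and Stemmer~\cite{CNSS} gave a quadratic attack that biases \texttt{CountSketch} and the AMS sketch under any correct estimator. Ahmadian, Cohen and Stemmer~\cite{ACS} extended it to all matrices. Finally, Cohen and Stemmer~\cite{CS} showed that, at a small constant relative error, $\tilde O(k^2)$ queries force errors from every responder for every linear sketch, even a responder with unlimited memory. Quadratic attacks are also known for cardinality sketches~\cite{OneAttack}.

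These results invite the conclusion that every fixed compressed representation has a quadratic, or at best polynomial, lifetime. Indeed, \cite{CNSS} suggests that its attack may carry over to neural networks, and~\cite{ACS} presents the barrier as a cost of compression. We ask whether this is so: can a fixed sketching map, defended only by the responder that reads its output, survive far more than $k^2$ adaptive inputs?

\subsection*{Contribution}

We show that it can. Vectors from $\{0,\dots,\Delta\}^n$ arrive one at a time, and each is replaced by its image under a fixed secret map. The responder sees only these sketches. After each arrival it estimates the Euclidean distance from the new vector to {\em every} earlier one. The attacker is computationally unbounded and sees all estimates and all sketches. When $n$, $\Delta$ and the inverse failure probability are polynomial in the number $Q$ of inputs, Theorem~\ref{main:thm} gives the following trade-offs.

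\begin{center}
\begin{tabular}{ll}
\hline
Bits per sketch $k$ & Approximation factor $B$\\
\hline
$O(Q^{\gamma})$, for any fixed $\gamma>0$ & $2^{O(1/\gamma)}$\\
$2^{O(\sqrt{\log Q})}$ & $2^{O(\sqrt{\log Q})}$\\
$\mathrm{polylog}(Q)$ & $Q^{O(1/\log\log Q)}$\\
\hline
\end{tabular}
\end{center}

All three are instances of $Q=k^{\Omega(\log B)}$. Thus no single polynomial in $k$ bounds the lifetime of constant-factor distance sketches, and no polynomial in $k$ and $B$ bounds it in general. To our knowledge, no fixed map in high dimension was known to support more than $\tilde O(k^2)$ unrestricted adaptive inputs at a constant factor, even with the sketches hidden. With the sketches visible, as they are here, every linear map fails after $k+3$ inputs (Remark~\ref{linear:rem}).

The responder is deterministic and does not know the key. Its estimates can therefore be published or used in any downstream computation, such as nearest neighbor search or clustering. The result extends to Hamming distance, to $\ell_p$ for $p\le2$, and to every norm that has a constant-size non-adaptive sketch.

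\medskip
{\bf Technique:} We first map each input to features whose inner products approximate a Gaussian kernel, so that distant inputs become nearly orthogonal. We then apply a Gaussian matrix. Our main analytic lemma says that the error of this linear sketch on a pair of adaptive queries is controlled by the total overlap of each with the queries that preceded it. The number of queries enters only through a logarithm. Hence the attacker can damage the sketch at a point only by first placing a crowd of inputs nearby.

The second idea is to put the crowd to work. Each input is hashed to an address in $[q]^L$. For every $i\le L$ and every axis-parallel line of the grid $[q]^i$ there is an independent matrix, and an input is sketched with the matrices of the lines through the first $i$ digits of its address. A crowd of about $q^{i+1}$ inputs puts only $q^{O(1)}$ of them on any one line of $[q]^i$, which is too few to damage its matrix. The same crowd occupies every point of the grid. So any two of its members are linked by $i$ reliable comparisons, each changing one digit. For two close inputs we grow a ball around them until doubling its radius no longer multiplies its population by more than $q$. This takes fewer than $\log_q Q$ doublings, which is the source of the approximation factor.

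It remains to decide which comparisons to believe. The responder does not know where the crowds are, and an input from a damaged region can imitate the sketch of any earlier input. We estimate the crowding around each input from coarse scales to fine ones. The test we use asks only whether {\em some} earlier input resembles the new one. An imitation can pass this test only if a real neighbor exists.

\medskip
{\bf Remark:} The separation is asymptotic, and our constants are large. We do not obtain a $(1+\epsilon)$-approximation, and we do not prove that the trade-off is optimal. The key has size polynomial in $Q$. The responder stores all sketches, and it must see every sketch that the attacker sees. The attacks of~\cite{CNSS,ACS,CS} allow the responder such memory and place no limit on the description of the matrix.

\medskip
{\bf Related work:} The closest positive result is due to Gribelyuk, Lin, Woodruff, Yu and Zhou~\cite{GLWYZ}, who estimate $F_2$ robustly on turnstile streams in polylogarithmic space (see also~\cite{GLLMWYZ}). We share with them the idea of learning from the attacker's own inputs. Their algorithm, however, reads the raw updates and changes its measurements, with new randomness, as it runs. It is not a fixed map. Cohen, Singhal and Stemmer~\cite{CSS} pass the quadratic barrier for cardinality sketches when each key takes part in few queries. Our Lemma~\ref{gauss:lemma} is a geometric statement of that kind, but our theorem places no restriction on the inputs. Cherapanamjeri and Nelson~\cite{CN} answer adaptive distance queries with storage per point that is at least the dimension. Mironov, Naor and Segev~\cite{MNS} study sketches whose shared randomness is known to the attacker, and Boyle, LaVigne and Vaikuntanathan~\cite{BLV} study robust property-preserving hashing with a stateless evaluator.

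We use several known tools. The features are those of Rahimi and Recht~\cite{RR}. A Gaussian sketch is known to tolerate a linear number of queries whose sketches are revealed~\cite[Section~5.1.1]{WZ}, and the proof of Lemma~\ref{gauss:lemma} starts from the same orthogonalization. Ball growing goes back to Awerbuch~\cite{Awerbuch}, and correcting one digit at a time is standard in hypercube routing~\cite{Valiant}.

\medskip
{\bf Overview:} Section~\ref{sec:construction} describes the sketch and derives the main theorem from three properties. These are established in Sections~\ref{sec:addresses}--\ref{sec:estimator}, which treat the addresses, the fingerprints and the crowding estimator. Section~\ref{sec:gaussproof} proves the lemma on Gaussian sketches. Section~\ref{sec:extension} covers other distances.

\section{Preliminaries}\label{sec:prelim}

Vectors are in boldface, $\|\cdot\|$ is the Euclidean norm, and $[m]=\{1,\dots,m\}$. The domain is $\X=\{0,\dots,\Delta\}^n$. With $A=\lceil\log_2(\Delta\sqrt n)\rceil$, the distance between distinct points of $\X$ lies in $[1,2^A]$. A {\em scale} is an integer $a\in\{0,\dots,A\}$.

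\begin{definition}[Robust distance sketch]\label{robust:def}
A $k$-bit distance sketch consists of a distribution over keys $\rho$, a map $\sketch_\rho:\X\to\{0,1\}^k$ for each key, and a responder. The key is drawn once. At step $t=1,\dots,Q$ the attacker chooses $\bv^{(t)}\in\X$, both parties receive $\sketch_\rho(\bv^{(t)})$, and the responder announces estimates $\hat d(s,t)$ for all $s<t$. The sketch is $(Q,B,\delta)$-{\em robust} if for every attacker, with probability at least $1-\delta$,
\[
\|\bv^{(s)}-\bv^{(t)}\|\le\hat d(s,t)\le B\,\|\bv^{(s)}-\bv^{(t)}\|\qquad\text{for all }s<t\le Q .
\]
\end{definition}

\begin{remark}\label{linear:rem}
For a linear map, estimating distances from two sketches is the same task as estimating norms from one. This is the task attacked in~\cite{HW,ACS,CS}, where the attacker sees only the estimates. If it also sees the sketches, a matrix with $k<n$ rows fails immediately over $\R^n$. The attacker submits $k+1$ standard basis vectors and computes a nonzero $\bv$ in their span whose sketch is zero. It then submits $\boldsymbol 0$, followed by one of $\bv$ and $2B\bv$ chosen at random.
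\end{remark}

\subsection{Parameters}

Fix $Q\ge2$ and $\delta\in(0,1/2]$. Let $C_0\ge512$ be a sufficiently large absolute constant, let
\[
\lambda=\lceil C_0\log_2(Q(A+1)/\delta)\rceil ,
\]
and let $q\ge\lambda$ be a power of two. Put
\[
L=\lceil\log_qQ\rceil,\qquad D=q^{83},\qquad \eta=q^{-3}/Q,\qquad
\I=\big\{\,[i]\setminus\{m\}:1\le m\le i\le L\,\big\}.
\]
The family $\I$ contains $\emptyset$ and the prefixes $[j]$ for $j<L$. Note that $|\I|\le L^2$, that $L\le\lambda$, and that $q^{|I|}<Q$ for $I\in\I$.

\subsection{Kernel features}

The kernel at scale $a$ is
\[
\kappa_a(\bv,\bw)=q^{-\|\bv-\bw\|^2/4^{a+3}} .
\]
It is at least $q^{-1}$ at distance at most $2^{a+3}$, and less than $q^{-4}$ at distance more than $2^{a+4}$. We add a diagonal term to keep Gram matrices well conditioned.

\begin{lemma}[Features]\label{features:lemma}
For some $M=O(\eta^{-2}(n\log(\Delta+1)+\lambda))$ there are random maps $\Phi_a:\X\to\R^{2M}$ with $\|\Phi_a(\bv)\|^2=3$ such that, with probability at least $1-\delta/3$, for all $a,\bv,\bw$,
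\begin{equation}\label{features:eq}
\big|\langle\Phi_a(\bv),\Phi_a(\bw)\rangle-\kappa_a(\bv,\bw)-2\cdot\mathbf 1_{\bv=\bw}\big|\le\eta .
\end{equation}
In that case the Gram matrix of the features of at most $Q$ distinct points is $\succeq\Id$.
\end{lemma}
\begin{proof}
Draw $\bxi$ from $\mathcal N(0,(2\ln q/4^{a+3})\Id)$ with probability $1/3$, and uniformly from $[0,2\pi]^n$ otherwise. Since $\bv-\bw$ is an integer vector, $3\,\E\cos\langle\bxi,\bv-\bw\rangle=\kappa_a(\bv,\bw)+2\cdot\mathbf 1_{\bv=\bw}$. For independent copies $\bxi_1,\dots,\bxi_M$ let
\[
\Phi_a(\bv)=\sqrt{3/M}\,\big(\cos\langle\bxi_j,\bv\rangle,\ \sin\langle\bxi_j,\bv\rangle\big)_{j\in[M]} .
\]
Hoeffding's inequality and a union bound give \eqref{features:eq}. The kernel $\kappa_a$ is positive semidefinite, so the Gram matrix has least eigenvalue at least $2-Q\eta\ge1$.
\end{proof}

From here on we fix feature maps that satisfy \eqref{features:eq}. They may be public.

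\section{Sketch Description}\label{sec:construction}

The secret key has two independent components:
\begin{itemize}
\item A $Q$-wise independent hash function $H$. It gives each $\bv\in\X$ a $\lambda$-bit {\em tag} and $\lambda$ {\em addresses} $\omega^c(\bv)\in[q]^L$, one for each {\em copy} $c\in[\lambda]$.
\item An independent $D\times2M$ matrix with i.i.d.\ $\mathcal N(0,1/D)$ entries for each {\em bucket}. A bucket of {\em type} $(c,a,I)$, where $c$ is a copy, $a$ is a scale and $I\in\I$, is specified by a string $\sigma\in[q]^I$. It contains the inputs whose address $\omega^c(\bv)$ equals $\sigma$ on the positions $I$.
\end{itemize}

\subsection{The Sketching Map}

An input lies in one bucket of each type, and Algorithm~\ref{algo:sketch} records a {\em fingerprint} for each. Two inputs {\em match at} $(c,a,I)$ if they lie in the same bucket of this type, neither fingerprint is $\bot$, and the inner product of the fingerprints is at least $1/(2q)$. This can be decided from the two sketches.

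\begin{algorithm2e}
\caption{$\sketch_\rho(\bv)$}\label{algo:sketch}
\DontPrintSemicolon
\ForEach{type $(c,a,I)$}{
 $\by\gets G\,\Phi_a(\bv)$, where $G$ is the matrix of the bucket of this type that contains $\bv$\;
 \lIf{$\|\by\|>2$}{$\bff^{(c,a,I)}\gets\bot$}
 \lElse{$\bff^{(c,a,I)}\gets\by$ with each entry rounded toward $0$ to a multiple of $q^{-45}$}
}
\Return{$H(\bv)$ and all fingerprints $\bff^{(c,a,I)}$}
\end{algorithm2e}

\subsection{The Responder}

A repeated input has a repeated sketch and tells the attacker nothing. The responder treats inputs with equal tags as one point. We will see that distinct inputs get distinct tags with high probability. So from now on $\bv^{(1)},\bv^{(2)},\dots$ denote the at most $Q$ {\em distinct} inputs, in order of first appearance, and we refer to them by their indices. Write $d(s,t)=\|\bv^{(s)}-\bv^{(t)}\|$ and $\kappa_a(s,t)=\kappa_a(\bv^{(s)},\bv^{(t)})$, and let
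\[
\Ball_t(R)=\{u\le t:d(u,t)\le R\},\qquad N_t(R)=|\Ball_t(R)| .
\]

\begin{definition}[Crowding]
The crowding of input $t$ at scale $a$ is
\[
h_t(a)=\max_{b\in\{0,1,2,\dots\}}\big(\log_qN_t(2^{a+b})-b\big).
\]
\end{definition}

Thus $N_t(2^{a+b})\le q^{h_t(a)+b}$ for all $b\ge0$. We have $0\le h_t(a)\le L$ and $h_t(A)=\log_qt$. From the definition and the monotonicity of $N_t$,
\begin{equation}\label{hrec:eq}
h_t(a)=\max\{\log_qN_t(2^a),\ h_t(a+1)-1\}\qquad\text{and}\qquad h_t(a)\le h_t(a+1).
\end{equation}
If $u\in\Ball_t(3\cdot2^a)$ then $\Ball_u(2^{a+b})\subseteq\Ball_t(2^{a+b+2})$ for all $b\ge0$. Hence
\begin{equation}\label{hnbr:eq}
u\in\Ball_t(3\cdot2^a)\quad\Longrightarrow\quad h_u(a)\le h_t(a)+2 .
\end{equation}

The responder (Algorithm~\ref{algo:responder}) computes estimates $g_t(a)$ of the crowding. It maintains a graph whose edges are the matches it trusts, and it reports shortest path distances.

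\begin{algorithm2e}
\caption{\texttt{Responder}, on the sketch of the $t$-th distinct input}\label{algo:responder}
\DontPrintSemicolon
$g_t(A)\gets\lceil\log_qt\rceil$\;
\For(\tcp*[h]{Estimate crowding}){$a=A-1,\dots,0$}{
 $g\gets g_t(a+1)$\;
 \lIf{$g\le8$, or for every copy $c$ input $t$ matches some $s<t$ at $(c,a,[g-3])$}{$g_t(a)\gets g$}
 \lElse{$g_t(a)\gets g-1$}
}
\ForEach(\tcp*[h]{Add trusted edges}){$s<t$, scale $a$ and $I\in\I$}{
 \If{$s,t$ match at $(1,a,I)$ and $\max\{g_s(a),g_t(a)\}\le|I|+13$}{add an edge $\{s,t\}$ of length $2^{a+4}$}
}
\Return{the shortest path distances $\hat d(s,t)$ for $s<t$}
\end{algorithm2e}

The following lemma is proved in Sections~\ref{sec:addresses}--\ref{sec:estimator}.

\begin{lemma}[Properties of the sketch]\label{props:lemma}
For every attacker, with probability at least $1-2\delta/3$, distinct inputs have distinct tags and the following hold for all inputs, scales and copies.
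\begin{itemize}
\item[(P1)] If $i\ge1$ and $N_t(2^a)\ge q^{i+1}$, then every string in $[q]^i$ is a prefix of the copy-$c$ address of some input in $\Ball_t(3\cdot2^a)$.
\item[(P2)] Suppose that $s\ne t$ share a bucket of type $(c,a,I)$ and $h_s(a),h_t(a)\le|I|+13$. Then they match at $(c,a,I)$ if $d(s,t)\le2^{a+3}$, and they do not if $d(s,t)>2^{a+4}$.
\item[(P3)] $h_t(a)\le g_t(a)\le h_t(a)+8$.
\end{itemize}
\end{lemma}

\begin{theorem}[Robust distance sketch]\label{main:thm}
For every power of two $q\ge\lambda$, Algorithms~\ref{algo:sketch} and~\ref{algo:responder} form a $(Q,B,\delta)$-robust distance sketch with
\[
k\le(A+1)\,q^{88}\qquad\text{and}\qquad B=16\,L\,2^{L},\qquad\text{where }L=\lceil\log_qQ\rceil .
\]
The size of the key and the running times are polynomial in $n$, $\log(\Delta+1)$, $Q$ and $q$, with unit-cost real operations.
\end{theorem}
\begin{proof}
A fingerprint has $D$ entries of at most $46\log_2q\le q$ bits each. There are at most $(A+1)\lambda L^2\le(A+1)q^3$ types, and $H(\bv)$ has at most $q^3+q$ bits. This gives the bound on $k$. There are fewer than $Q$ buckets of each type, which gives the bounds on the key and the running times. The conclusions of Lemmas~\ref{features:lemma} and~\ref{props:lemma} hold together with probability at least $1-\delta$, and we assume that they do.

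If an edge $\{s,t\}$ of length $2^{a+4}$ is added, then $h_s(a),h_t(a)\le|I|+13$ by (P3), and so $d(s,t)\le2^{a+4}$ by (P2). The triangle inequality gives $\hat d\ge d$.

For the other direction, fix $s<t$ and let $a_0=\lceil\log_2d(s,t)\rceil$. Choose an integer $a\ge a_0$ that maximizes $\log_qN_t(2^a)-a$. Since $N_t$ is constant from $2^A$ on, $a\le A$. Put $h=\log_qN_t(2^a)$. By maximality $h_t(a)=h$. Also $N_t(2^{a_0})\ge2$, so
\begin{equation}\label{grow:eq}
a-a_0\le h-\log_qN_t(2^{a_0})<L .
\end{equation}
Let $i=\max\{1,\lfloor h\rfloor-1\}$, so that $i\le L$ and $h<i+2$. We choose inputs $u_0=s,u_1,\dots,u_i=t$ in $\Ball_t(3\cdot2^a)$ such that the copy-$1$ address of $u_m$ agrees with that of $t$ in positions $1,\dots,m$, and with that of $s$ in positions $m+1,\dots,i$. If $i=1$ there is nothing to choose. Otherwise $N_t(2^a)\ge q^{i+1}$, and (P1) provides $u_1,\dots,u_{i-1}$.

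Consider $u_{m-1}$ and $u_m$, and let $I=[i]\setminus\{m\}$. They share a bucket of type $(1,a,I)$, and their distance is at most $6\cdot2^a\le2^{a+3}$. By \eqref{hnbr:eq}, each has crowding at most $h+2<|I|+5$ at scale $a$. By (P3), each has estimated crowding at most $|I|+13$. So either they coincide, or they match by (P2) and are joined by an edge of length $2^{a+4}$ by step $t$. Using \eqref{grow:eq} and $2^{a_0}<2\,d(s,t)$,
\[
\hat d(s,t)\le i\cdot2^{a+4}\le L\cdot2^{a_0+L+3}\le16\,L\,2^L\,d(s,t). \qedhere
\]
\end{proof}

If $n$, $\Delta$ and $1/\delta$ are polynomial in $Q$, then $A$ and $\lambda$ are $O(\log Q)$. The three rows of the table in Section~\ref{sec:intro} follow by taking $q$ to be the least power of two that is at least $\lambda$ and at least $Q^{\gamma/89}$, $2^{\sqrt{\log_2Q}}$ or $1$, respectively.

\section{Address distribution}\label{sec:addresses}

The {\em mass} of input $t$ at a type is
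\[
m_t(c,a,I)=\sum_u\kappa_a(u,t),
\]
where the sum is over the inputs $u<t$ in the same bucket of type $(c,a,I)$ as $t$. In this section we relate mass to crowding. The difficulty is that the attacker picks $\bv^{(t)}$ after seeing the earlier addresses, so the addresses in a ball around $\bv^{(t)}$ need not be random. We move the center of the ball to its earliest member.

\begin{lemma}[Addresses]\label{address:lemma}
With probability at least $1-\delta/3$, distinct inputs have distinct tags, (P1) holds, and for all $t,a,I$:
\begin{itemize}
\item[(i)] $m_t(c,a,I)\le6\,q^{h_t(a)+5-|I|}+2\lambda$ for every copy $c$;
\item[(ii)] if $h_t(a)\le|I|-5$, then $m_t(c,a,I)<1/(10q)$ for at least one copy $c$.
\end{itemize}
\end{lemma}
\begin{proof}
Condition on the matrices and on the attacker's coins. Then $\bv^{(t)}$ is determined by the hash values of the earlier inputs. By $Q$-wise independence, $H(\bv^{(t)})$ is uniform given these values. In particular, two tags collide with probability at most $Q^22^{-\lambda}$.

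For an index $z$ and a scale $a$, let $V(z,a)$ be the sequence of inputs $u\ge z$ with $d(u,z)\le2^{a+1}$. Whether $u$ belongs to it is decided before $H(\bv^{(u)})$ is revealed. So in each copy the addresses along $V(z,a)$ are an initial segment of an i.i.d.\ uniform sequence. Among the first $r\le Q$ terms of such a sequence:
\begin{itemize}
\item the number $X$ that equal a given $\sigma\in[q]^I$ on $I$ has mean $\mu=rq^{-|I|}$ and $\E\,2^X\le e^\mu$, so $X>2\mu+\lambda$ with probability at most $2^{-\lambda}$;
\item if $r\ge q^{i+1}$, some prefix in $[q]^i$ is missing with probability at most $q^ie^{-q}\le Qe^{-\lambda}$.
\end{itemize}
We exclude these events for all $z,a,c,r,I,\sigma,i$.

Given $t$ and $a$, let $z$ be the least index in $\Ball_t(2^a)$. Then
\[
\Ball_t(2^a)\subseteq V(z,a)\cap[t]\subseteq\Ball_t(3\cdot2^a),
\]
and the middle set is an initial segment of $V(z,a)$. This gives (P1). It also shows that, for any bucket with position set $I$,
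\begin{equation}\label{load:eq}
\text{at most }\ 2q^{-|I|}N_t(2^{a+2})+\lambda\ \text{ members of $\Ball_t(2^a)$ lie in the bucket.}
\end{equation}
This holds for all integers $a\ge0$, since the balls do not change beyond $a=A$.

Let $w_0=1$ and $w_b=q^{-4^{b-1}}$ for $b\ge1$. Then $\sum_bw_b\le2$ and $\sum_bw_bq^b\le3$. For $b\ge1$ we have $\kappa_a\le w_b$ at distances greater than $2^{a+2+b}$. So for every $U\subseteq[t]$,
\begin{equation}\label{shell:eq}
\sum_{u\in U}\kappa_a(u,t)\le\sum_{b\ge0}w_b\,\big|U\cap\Ball_t(2^{a+3+b})\big| .
\end{equation}
When $U$ lies in one bucket, \eqref{load:eq} bounds the $b$-th cardinality by $2q^{h_t(a)+5+b-|I|}+\lambda$. This gives (i).

For (ii), take $U=[t-1]$ in \eqref{shell:eq} to get $\sum_{u<t}\kappa_a(u,t)\le3q^{h_t(a)+3}$. Condition on the history up to the choice of $\bv^{(t)}$, which determines $h_t(a)$, and suppose that $h_t(a)\le|I|-5$. Over the addresses of $\bv^{(t)}$, the masses $m_t(c,a,I)$ for $c\in[\lambda]$ are independent, and each has mean at most $3q^{h_t(a)+3-|I|}\le3q^{-2}$. By Markov's inequality, each reaches $1/(10q)$ with probability at most $30/q\le1/2$. So all of them do with probability at most $2^{-\lambda}$.

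The excluded events have total probability at most $\lambda(A+1)Q^{O(1)}2^{-\lambda}$, which is at most $\delta/3$ when $C_0$ is large.
\end{proof}

\section{Fingerprints}\label{sec:fingerprints}

We now consider a single matrix $G$. A sequence $\bphi_1,\bphi_2,\dots$ is {\em adaptive} if each $\bphi_t$, and the decision to stop, is a function of $G\bphi_1,\dots,G\bphi_{t-1}$ and of randomness independent of $G$. The following lemma is proved in Section~\ref{sec:gaussproof}.

\begin{lemma}[Gaussian sketches under adaptive queries]\label{gauss:lemma}
Let $G$ have $D$ rows and i.i.d.\ $\mathcal N(0,1/D)$ entries, and let $\epsilon\in(0,1)$. Let $\bphi_1,\bphi_2,\dots$ be an adaptive sequence of at most $Q$ vectors whose Gram matrix $K$ always satisfies $K\succeq\Id$ and $K_{tt}\le3$. Put $\by_t=G\bphi_t$ and $\ell_t=\sum_{u\le t}|K_{tu}|$. With probability at least $1-6Q^4e^{-\epsilon^2D/128}$,
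\begin{align}
|\langle\by_s,\by_t\rangle-K_{st}|&\le\epsilon\,\ell_s\ell_t&&\text{for all }s,t,\label{gauss1:eq}\\
|\langle\by_s,\by_t\rangle|&\le\|\by_s\|\Big(\epsilon+2\sum_{u<t}|K_{tu}|\Big)&&\text{for all }s<t.\label{gauss2:eq}
\end{align}
\end{lemma}

In \eqref{gauss1:eq}, each query is charged only for its overlap with {\em earlier} queries. In \eqref{gauss2:eq}, the overlaps of query $s$ play no role. This is what protects against imitations.

\begin{lemma}[Matches]\label{match:lemma}
Except on an event of probability at most $\delta/3$, the conclusions of Lemma~\ref{address:lemma} imply (P2) and the following: if $t$ matches some $s<t$ at $(c,a,I)$, then $m_t(c,a,I)\ge1/(10q)$.
\end{lemma}
\begin{proof}
Fix a bucket of type $(c,a,I)$ with matrix $G$. The sketches depend on $G$ only through the products $G\Phi_a(\bv)$ for inputs $\bv$ in this bucket. So the features of these inputs form an adaptive sequence, and it satisfies the hypotheses of Lemma~\ref{gauss:lemma} by Lemma~\ref{features:lemma}. Take $\epsilon=q^{-41}$, so that $\epsilon^2D=q\ge\lambda$. There are at most $\lambda(A+1)L^2Q$ buckets. Hence, when $C_0$ is large, \eqref{gauss1:eq} and \eqref{gauss2:eq} hold in all of them with probability at least $1-\delta/3$. We keep the global indices for the inputs of a bucket.

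Rounding moves a vector by at most $\sqrt D\,q^{-45}\le q^{-3}$ and does not increase its norm. So for fingerprints other than $\bot$,
\begin{equation}\label{round:eq}
|\langle\bff_s,\bff_t\rangle-\langle\by_s,\by_t\rangle|\le4q^{-3}.
\end{equation}

Suppose that $h_t(a)\le|I|+13$. By \eqref{features:eq} and Lemma~\ref{address:lemma}(i),
\[
\ell_t\le3+m_t(c,a,I)+Q\eta\le6q^{18}+2\lambda+4\le q^{19}.
\]
If the same holds for $s\neq t$, then the errors in \eqref{gauss1:eq} for the pairs $(s,s)$, $(t,t)$ and $(s,t)$ are at most $q^{-3}$. Thus $\|\by_s\|^2,\|\by_t\|^2\le4$, and neither fingerprint is $\bot$. By \eqref{features:eq} and \eqref{round:eq},
\[
|\langle\bff_s,\bff_t\rangle-\kappa_a(s,t)|\le6q^{-3}.
\]
Since $q^{-4}+6q^{-3}<1/(2q)<q^{-1}-6q^{-3}$, property (P2) follows.

Finally, suppose that $t$ matches $s<t$, with no assumption on crowding. Then $\|\by_s\|\le2$. By \eqref{round:eq}, \eqref{gauss2:eq} and \eqref{features:eq},
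\[
\frac1{2q}-4q^{-3}\le\langle\by_s,\by_t\rangle\le2\big(\epsilon+2m_t(c,a,I)+2Q\eta\big)\le4m_t(c,a,I)+6q^{-3}.
\]
Hence $m_t(c,a,I)\ge1/(10q)$.
\end{proof}

\section{The Crowding Estimator}\label{sec:estimator}

\begin{proof}[Proof of Lemma~\ref{props:lemma}]
The conclusions of Lemmas~\ref{address:lemma} and~\ref{match:lemma} hold together with probability at least $1-2\delta/3$. They include the claim on tags, (P1) and (P2). We deduce (P3) for each $t$ by downward induction on $a$. It holds for $a=A$ because $h_t(A)=\log_qt$.

Let $g=g_t(a+1)\le L$, and assume that $h_t(a+1)\le g\le h_t(a+1)+8$. By \eqref{hrec:eq} we have $h_t(a)\le g$. If $g\le8$, then $g_t(a)=g\le h_t(a)+8$ and we are done. Otherwise let $j=g-3$, and say that the test {\em fires} if in every copy $c$ input $t$ matches an earlier input at $(c,a,[j])$.

{\em Case 1: the test fires}, so $g_t(a)=g$. By Lemma~\ref{match:lemma}, $m_t(c,a,[j])\ge1/(10q)$ in every copy. By Lemma~\ref{address:lemma}(ii), $h_t(a)>j-5=g-8$. So (P3) holds.

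{\em Case 2: the test does not fire}, so $g_t(a)=g-1$. By \eqref{hrec:eq}, $g-1\le h_t(a+1)+7\le h_t(a)+8$. It remains to show that $h_t(a)\le g-1$. As $h_t(a+1)-1\le g-1$, by \eqref{hrec:eq} it suffices to show that $N_t(2^a)\le q^{g-1}$.

Suppose instead that $N_t(2^a)>q^{g-1}=q^{j+2}$, and fix a copy $c$. By (P1) with $i=j+1$, some $u\in\Ball_t(3\cdot2^a)$ has an address that agrees with that of $t$ in the first $j$ positions and differs in position $j+1$. Then $u<t$, and the two inputs share a bucket of type $(c,a,[j])$. We have $h_t(a)\le j+3$, and $h_u(a)\le j+5$ by \eqref{hnbr:eq}. So they match by (P2). This holds in every copy, so the test fires, a contradiction.
\end{proof}

\section{Proof of Lemma~\ref{gauss:lemma}}\label{sec:gaussproof}

The vectors $\by_t$ can be badly distorted. We will see that the sketches of the {\em dual} basis never are, because each is a martingale with bounded variance. We first bound the norm of such a martingale.

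\begin{lemma}\label{mart:lemma}
Let $\be_1,\dots,\be_Q\in\R^D$ and $\gamma_1,\dots,\gamma_Q\in\R$ be random. Suppose that $\be_\tau$ has law $\mathcal N(0,\Id/D)$ given $\gamma_1,\dots,\gamma_\tau$ and $\be_1,\dots,\be_{\tau-1}$, and that $V=\sum_\tau\gamma_\tau^2\le4$ always. Then $\bz=\sum_\tau\gamma_\tau\be_\tau$ satisfies
\[
\Pr\big[\,|\|\bz\|^2-V|>\epsilon\,\big]\le2e^{-\epsilon^2D/128}\qquad\text{for }\epsilon\in(0,1).
\]
\end{lemma}
\begin{proof}
Let $\gamma_{Q+1}=\sqrt{4-V}$, let $\be_{Q+1}\sim\mathcal N(0,\Id/D)$ be independent of everything else, and let $\bz'=\bz+\gamma_{Q+1}\be_{Q+1}$. For $\boldsymbol\theta\in\R^D$, the process
\[
\exp\Big(\mathrm i\sum_{\tau\le t}\gamma_\tau\langle\boldsymbol\theta,\be_\tau\rangle+\frac{\|\boldsymbol\theta\|^2}{2D}\sum_{\tau\le t}\gamma_\tau^2\Big)
\]
is a bounded martingale with mean $1$. Its value at $t=Q+1$ shows that $\bz'\sim\mathcal N(0,4\,\Id/D)$. Averaging $\|\bz'\|^2-4$ over $\be_{Q+1}$ gives $\|\bz\|^2-V$. By Jensen's inequality and the standard bound on the $\chi^2$ moment generating function,
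\[
\E\,e^{\mu(\|\bz\|^2-V)}\le\E\,e^{\mu(\|\bz'\|^2-4)}\le e^{32\mu^2/D}\qquad\text{for }|\mu|\le D/16 .
\]
Apply Markov's inequality with $\mu=\pm\epsilon D/64$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{gauss:lemma}]
Apply Gram--Schmidt to write $\bphi_t=\sum_{\tau\le t}T_{t\tau}\bpsi_\tau$, with orthonormal $\bpsi_\tau$ and lower triangular $T$. Then $K=TT^\top$. Let $\be_\tau=G\bpsi_\tau$. The unit vector $\bpsi_\tau$ is determined by the history and is orthogonal to all earlier queries. So $\be_\tau\sim\mathcal N(0,\Id/D)$ given the history up to the choice of $\bphi_\tau$.

Let $W=T^{-1}$. It is lower triangular, and its row $\tau$ is determined by $\bphi_1,\dots,\bphi_\tau$. Since $W^\top W=K^{-1}\preceq\Id$, every column of $W$ has norm at most $1$. If the sequence stops early, we pad $W$ with zeros and $(\be_\tau)$ with independent Gaussians. For $u,t\in[Q]$ define
\[
\bbeta_{u,t}=\big(W_{\tau u}\mathbf 1_{\tau\le t}\big)_{\tau\in[Q]},\qquad \bb_{u,t}=\sum_{\tau\le t}W_{\tau u}\be_\tau .
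\]
Lemma~\ref{mart:lemma} applies to each of the at most $2Q^4$ coefficient sequences $\bbeta_{u,s}\pm\bbeta_{v,t}$. By polarization, with probability at least $1-4Q^4e^{-\epsilon^2D/128}$,
\begin{equation}\label{dual:eq}
\big|\langle\bb_{u,s},\bb_{v,t}\rangle-\langle\bbeta_{u,s},\bbeta_{v,t}\rangle\big|\le\epsilon\qquad\text{for all }u,s,v,t .
\end{equation}
In particular $\|\bb_{u,t}\|\le2$.

From $T=KW^\top$ we get $T_{t\tau}=\sum_{u\le\tau}K_{tu}W_{\tau u}$. So row $t$ of $T$ is $\sum_{u\le t}K_{tu}\bbeta_{u,t}$, and
\begin{equation}\label{expand:eq}
\by_t=\sum_{\tau\le t}T_{t\tau}\be_\tau=\sum_{u\le t}K_{tu}\bb_{u,t}=\sum_{u<t}K_{tu}\bb_{u,t-1}+T_{tt}\be_t .
\end{equation}
As $K_{st}$ is the inner product of rows $s$ and $t$ of $T$,
\[
\langle\by_s,\by_t\rangle-K_{st}=\sum_{u\le s}\sum_{v\le t}K_{su}K_{tv}\big(\langle\bb_{u,s},\bb_{v,t}\rangle-\langle\bbeta_{u,s},\bbeta_{v,t}\rangle\big).
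\]
Together with \eqref{dual:eq}, this gives \eqref{gauss1:eq}.

For $s<t$, the vector $\by_s$ is determined before $\be_t$ is revealed. So with probability at least $1-2Q^2e^{-\epsilon^2D/8}$ we have $|\langle\by_s,\be_t\rangle|\le\epsilon\|\by_s\|/2$ for all $s<t$. Since $|T_{tt}|\le\sqrt3$ and $\|\bb_{u,t-1}\|\le2$, the last expression in \eqref{expand:eq} gives \eqref{gauss2:eq}.
\end{proof}

\section{Extension: Other Distances}\label{sec:extension}

Sections~\ref{sec:construction}--\ref{sec:gaussproof} use only two facts about $d$. It is a metric whose nonzero values lie in $[1,2^A]$, and there are feature maps as in Lemma~\ref{features:lemma} for the kernels $q^{-d^2/4^{a+3}}$. On any finite subset of a Hilbert space these kernels are positive semidefinite, so exact feature maps exist. Hence Theorem~\ref{main:thm} holds for every such set, apart from the bounds on the key and the running times.

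For $p\in(0,2]$ let $F_p(\bz)=\sum_j|z_j|^p$, and let $F_0(\bz)$ be the number of nonzero entries of $\bz$.

\begin{corollary}\label{lp:coro}
For every $p\in[0,2]$, Theorem~\ref{main:thm} holds for estimating $F_p(\bv^{(s)}-\bv^{(t)})$, with the same sketch size and approximation factor $B^2$.
\end{corollary}
\begin{proof}
Let $d(\bv,\bw)=F_p(\bv-\bw)^{1/2}$. This is a metric on $\X$ with nonzero values in $[1,\Delta\sqrt n]$. For $\gamma>0$ and integer $\bz$, we can write $e^{-\gamma F_p(\bz)}=\E\cos\langle\bxi,\bz\rangle$, where $\bxi$ has i.i.d.\ entries. For $p>0$ the entries are suitably scaled symmetric $p$-stable variables, as in~\cite{Indyk}. For $p=0$ each entry is $0$ with probability $e^{-\gamma}$ and uniform on $[0,2\pi]$ otherwise. Use this law in place of the Gaussian in Lemma~\ref{features:lemma}, and square the estimates.
\end{proof}

Andoni, Krauthgamer and Razenshteyn~\cite{AKR} proved the following. Suppose that a finite-dimensional norm has an $s_0$-bit sketch that, for each fixed pair of vectors, distinguishes distance at most $1$ from distance more than $B_0$ with probability at least $2/3$. Then for $0<\epsilon<1/3$ the norm embeds linearly into $\ell_{1-\epsilon}$ with distortion $O(s_0B_0/\epsilon)$. Take $\epsilon=1/4$. The metric $\|\cdot\|_{3/4}^{3/8}$ on $\ell_{3/4}$ embeds isometrically into Hilbert space~\cite{Schoenberg}, so we obtain:

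\begin{corollary}
For such a norm, on any finite domain of aspect ratio $\Gamma$, there is a $(Q,\,O(s_0B_0)\cdot B^{8/3},\,\delta)$-robust distance sketch. Its size, and $B$, are as in Theorem~\ref{main:thm} with $A=O(\log(2s_0B_0\Gamma))$.
\end{corollary}

\section*{Conclusion}

A fixed compressed representation can outlast the quadratic barrier, and indeed any given polynomial bound, provided that it is nonlinear, the responder remembers, and a large constant approximation is acceptable. The main open question is whether $k^{\Theta(\log B)}$ is the true lifetime. We know of no attack of this size on arbitrary maps with a stateful responder. It is also open how far a fixed nonlinear map can go at accuracy $1+\epsilon$, and whether similar methods apply to additive estimates of inner products, or to heavy hitters of a sum of separately sketched vectors.

\end{document}
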